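\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\dP}{\dim_{\mathcal P}}
\newcommand{\uB}{\overline{\dim}_B}
\newcommand{\lB}{\underline{\dim}_B}

\title[The packing spectrum on a surface repeller]{The Packing Spectrum and the Box Dimension of a Smooth Surface Repeller}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the packing dimension of the level sets of Birkhoff averages on every transitive repeller of a $C^\infty$ surface map. No domination, bunching or genericity is assumed. If no smooth line field or pair of line fields along the repeller is invariant, the answer is a maximal Lyapunov dimension. Otherwise a second, transverse variational problem enters, as in Reeve's formula for Bedford--McMullen carpets. The same estimates show that the box dimension of every such repeller exists, which answers a question of Jurga for smooth surface maps.
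\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Suppose that $\Lambda$ is a repeller for a map $f$ and that $\varphi:\Lambda\to\R^d$ is continuous. Write $S_n\varphi=\sum_{k<n}\varphi\circ f^k$. Multifractal analysis asks for the Hausdorff dimension $\dH$ and the packing dimension $\dP$ of the level sets
\[
E_\varphi(\alpha):=\Big\{x\in\Lambda:\lim_{n\to\infty}\tfrac1nS_n\varphi(x)=\alpha\Big\}.
\]
The two resulting functions of $\alpha$ are the Hausdorff and packing spectra. The case $\varphi=0$ is the problem of finding the dimension of $\Lambda$ itself. We shall find the packing spectrum in the following setting.

\begin{defn}[Smooth surface repellers]
Let $U$ be an open subset of a Riemannian surface $M$ and let $f:U\to M$ be $C^\infty$. An infinite compact set $\Lambda=f(\Lambda)$ is a smooth surface repeller if it consists of the points whose forward orbits stay in $U$, if $\|(D_xf)^{-1}\|<1$ on $\Lambda$, and if $f|_\Lambda$ is topologically transitive.
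\end{defn}

For an invariant probability measure $\mu$ on $\Lambda$ we write $h(\mu)$ for its entropy, $\psi(\mu)$ for $\int\psi\,d\mu$, and $\lambda_1(\mu)\ge\lambda_2(\mu)$ for the integrals of its pointwise Lyapunov exponents. Let $\M_\alpha$ be the set of invariant $\mu$ with $\varphi(\mu)=\alpha$, and let $A(\varphi):=\{\alpha:\M_\alpha\neq\emptyset\}$. Outside $A(\varphi)$ the level sets are empty.

On a mixing conformal repeller both spectra equal $\sup_{\M_\alpha}h/\lambda_1$ (see \cite{FLW}). On a Bedford--McMullen carpet they may differ. There the Hausdorff spectrum was found by Barral, Mensi and Feng \cite{BM,BF}, and the packing spectrum by Reeve \cite{Re}, whose result in the plane reads as follows.

\begin{theorem}[Reeve]\label{reeve}
Let $\Lambda$ be a Bedford--McMullen carpet for $f(x,y)=(r_1x,r_2y)$, where $r_1>r_2$, and let $\pi(x,y)=y$. For $\alpha\in A(\varphi)$,
\[
\dP E_\varphi(\alpha)=\frac{1}{\log r_1}\sup_{\mu\in\M_\alpha}h(\mu)+\Big(\frac1{\log r_2}-\frac1{\log r_1}\Big)\sup_{\nu\in\M_\alpha}h(\pi_*\nu).
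\]
\end{theorem}

The two suprema are taken independently, because one geometric scale corresponds to two time scales. A different formula holds when the directions of expansion are well mixed. For $\chi_1\ge\chi_2>0$ define the Lyapunov dimension
\[
L(h,\chi_1,\chi_2):=\min\Big\{\frac h{\chi_2},\ 1+\frac{h-\chi_2}{\chi_1}\Big\}.
\]
B\'ar\'any, Jordan, K\"aenm\"aki and Rams \cite{BJKR}, building on \cite{BHR}, expressed the Hausdorff spectrum of a strongly irreducible planar self-affine set with the strong open set condition as a supremum of Lyapunov dimensions.

For nonlinear maps even the case $\varphi=0$ has been understood only in part. Feng and Simon \cite{FS} bounded the upper box dimension by the largest Lyapunov dimension. Falconer, Fraser and Lee \cite{FFL} computed the box dimension of certain triangular systems under a domination condition, following work on affine carpets \cite{LG,Bar,Fr}. Recently Li, Pan, Tong and Xu \cite{LPTX} proved that the Feng--Simon bound is sharp for generic surface repellers. We shall use the central result of their preprint, \cite[Theorems C and D]{LPTX}.

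\begin{theorem}[Li, Pan, Tong, Xu]\label{lptx}
Consider finitely many $C^\infty$ contracting embeddings of a bounded planar domain, with disjoint images contained in a compact subset of the domain. Suppose that the expanding map formed by their inverses has a dominated splitting over the attractor, and that some point of the attractor has two pasts with different strong unstable directions. Then a Bernoulli measure with positive weights, entropy $H$ and exponents $\chi_1\geq\chi_2$ has Hausdorff dimension $L(H,\chi_1,\chi_2)$.
\end{theorem}

Jurga \cite[Section 5]{Ju} asked whether the box dimension of an expanding repeller can fail to exist, and Banaji \cite{Ban} has shown that it can in dimension four. Our first result is that it cannot for a smooth surface map.

\begin{theorem}\label{box}
Every smooth surface repeller satisfies $\lB\Lambda=\uB\Lambda=\dP\Lambda$.
\end{theorem}

To give the value of this dimension, and of the whole packing spectrum, we need two definitions.

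\begin{defn}
A line field $F$ assigns to each $x\in\Lambda$ a line $F_x\subset T_xM$, and is locally the restriction of a $C^\infty$ line field on $M$. A web assigns to each $x\in\Lambda$ an unordered pair of distinct lines, and is locally given by two line fields. Either is called invariant if it is preserved by $Df$ at the points of $\Lambda$.
\end{defn}

\begin{defn}
Let $F$ be an invariant line field. A transverse coordinate is a $C^\infty$ submersion $u:V\to\R$, with $V\subset M$ open, such that $\ker d_xu=F_x$ on $\Lambda\cap V$. For ergodic $\nu$ let $\dim_F\nu$ be the supremum of $\dH u_*(\nu|_V)$ over all transverse coordinates, the dimension of a measure being the least dimension of a set of full measure. Put
\[
\tau_F(\alpha):=\lim_{\eps\to0}\ \sup\{\dim_F\nu:\nu\text{ ergodic},\ |\varphi(\nu)-\alpha|\le\eps\}.
\]
\end{defn}

Let $J:=\log|\det Df|$. The rates of expansion along and across $F$ are $a_F:=\log\|Df|_F\|$ and $b_F:=J-a_F$. With the convention $\sup\emptyset=0$, set
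\begin{align*}
s_0(\alpha)&:=\sup\big\{L(h(\mu),\lambda_1(\mu),\lambda_2(\mu)):\mu\in\M_\alpha\big\},\\
s_F(\alpha)&:=\sup\Big\{\frac{h(\mu)}{a_F(\mu)}+\Big(1-\frac{b_F(\mu)}{a_F(\mu)}\Big)\tau_F(\alpha):\mu\in\M_\alpha,\ a_F(\mu)\ge b_F(\mu)\Big\},\\
s^*_F(\alpha)&:=\sup\big\{L(h(\mu),b_F(\mu),a_F(\mu)):\mu\in\M_\alpha,\ a_F(\mu)\le b_F(\mu)\big\}.
\end{align*}

\begin{theorem}\label{main}
Let $\Lambda$ be a smooth surface repeller, let $\varphi:\Lambda\to\R^d$ be continuous and let $\alpha\in A(\varphi)$.
\begin{enumerate}
\item[(i)] If there is no invariant line field and no invariant web, then
\[\dP E_\varphi(\alpha)=s_0(\alpha).\]
\item[(ii)] If there is exactly one invariant line field $F$, then
\[\dP E_\varphi(\alpha)=\max\{s_F(\alpha),s_F^*(\alpha)\}.\]
\item[(iii)] If there are distinct invariant line fields $F$ and $G$, then
\[\dP E_\varphi(\alpha)=\max\{s_F(\alpha),s_G(\alpha)\}.\]
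\item[(iv)] If there is an invariant web $W$ but no invariant line field, then $\tilde\Lambda=\{(x,\ell):\ell\in W_x\}$ is a smooth surface repeller with two invariant line fields, and $\dP E_\varphi(\alpha)$ is the number given by (iii) for $\tilde\Lambda$ and the lift of $\varphi$.
\end{enumerate}
\end{theorem}

Reeve observed that on a carpet the packing spectrum can exceed the Hausdorff spectrum, and that it can stay below $\dP\Lambda$. We shall see that an invariant line field or web is necessary for the second phenomenon, and for the first at interior points of $A(\varphi)$.

There are two main difficulties. First, an invariant line field on $\Lambda$ need not come from an invariant foliation, so there is no factor map to play the part of $\pi$. We show that invariance to first order along $\Lambda$ forces invariance to infinite order, and that this is enough to count at every scale. Second, without domination the roles of the strong and weak directions change along an orbit. In case (ii) we cut each orbit at the time when the accumulated expansion across $F$ most exceeds that along $F$, and we estimate the two parts differently. Theorem \ref{lptx} is used only for the lower bounds $s_0$ and $s_F^*$. To reach it we pass to dominated subsystems, an idea taken from \cite{Ka,CPZ,MS,BJKR}.

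Section 2 reduces both theorems to two box counting estimates, and Section 3 studies invariant line fields. The lower and upper bounds occupy Sections 4 and 5. Section 6 concerns the shape of the spectrum, Section 7 contains examples, and Section 8 discusses what remains open.

\section{Inverse Branches and Words}

Subtracting a constant from $\varphi$, we assume until the end of Section 5 that $\alpha=0$. Constants $C,c>0$ never depend on the time or scale which is tending to infinity. Constants implicit in $O(\theta)$ do not depend on $\theta$ either.

We recall some standard facts (see \cite[Chapter 4]{PU}). There are $\rho,\kappa>0$ such that, for $x\in\Lambda$ and $n\ge0$, the map $f^n$ has a $C^\infty$ inverse $g_{x,n}$ on the convex ball $B(f^nx,4\rho)$ which sends $f^nx$ to $x$. We call it a \emph{branch} of length $|g_{x,n}|=n$. It is $e^{-\kappa n}$-Lipschitz and takes points of $\Lambda$ to $\Lambda$. Two branches of the same length which agree at a point agree wherever both are defined. If $d(f^kx,f^ky)\le\rho$ for $0\le k\le n$, then $y=g_{x,n}(f^ny)$.

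The set $\Lambda$ has no isolated points, periodic points are dense in it, and so are the iterated preimages of any point. Hence for each $\eta>0$ there is a finite set of branches, called \emph{connectors}, such that for any $x,y\in\Lambda$ one of them maps $B(x,3\rho)$ into $B(y,\eta)$. A set is $(n,\eta)$-separated if $\max_{0\le k\le n}d(f^kx,f^ky)>\eta$ for distinct $x,y$ in it.

Let $m_n(x):=\frac1n\sum_{k<n}\delta_{f^kx}$. We metrise the weak$^*$ topology by the norm
\[
\|m\|:=\Big|\int\varphi\,dm\Big|+\sup\Big\{\int\psi\,dm:\|\psi\|_\infty\le1,\ \mathrm{Lip}\,\psi\le1\Big\}.
\]
Since branches contract,
\begin{equation}\label{shadow}
\|m_k(g_{x,n}y)-m_k(x)\|\to0\quad(k\to\infty),
\end{equation}
uniformly in $x$, $y$ and $n\ge k$. For the same reason the Birkhoff sums of a Lipschitz function along these two orbits differ by $O(1)$. We also use the elementary bound
\begin{equation}\label{subadd}
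\phi_n\le q^{-1}S_n\phi_q+C_q
\end{equation}
for a subadditive sequence $(\phi_n)$ of continuous functions. It holds along any orbit segment which stays near $\Lambda$.

A \emph{disc} is a closed ball with centre in $\Lambda$ and radius at most $\rho$. A \emph{word} on a disc $B$ is a branch which maps $B$ into its interior. Distinct words of the same length have disjoint images. We write composition as juxtaposition, and $\W^j$ for the set of compositions of $j$ words from $\W$.

\begin{defn}
A non-empty set $\W$ of words of a common length $n$ is an $\eps$-model for an invariant measure $\mu$ if $\#\W\ge e^{n(h(\mu)-\eps)}$ and $\|m_n(wy)-\mu\|\le\eps$ for all $w\in\W$ and $y\in\Lambda\cap B$.
\end{defn}

If $\W$ is an $\eps$-model then so is $\W^j$.

\begin{lemma}\label{closing}
Let $\mu$ be ergodic and $\eps>0$. There is $\theta>0$ with the following property. Suppose that $\liminf\mu(P_n)>0$, and that for each $x\in P_n$ we are given a word $w_x=c_xg_{x,n}c'_x$ on $B$, where $c_x$ and $c_x'$ are branches of length at most $\theta n$. Then for large $n$ these words include an $\eps$-model for $\mu$.
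\end{lemma}
\begin{proof}
Apply the ergodic theorem and the Brin--Katok theorem \cite{BK}. For some small $\eta$ and all large $n$, the set $P_n$ contains an $(n,\eta)$-separated set of at least $e^{n(h(\mu)-\eps/2)}$ points with $\|m_n(x)-\mu\|\le\eps/2$. At the cost of a factor $Cn^2$ we may assume that $|c_x|$ and $|c_x'|$ are constant on this set, and that the points $f^nx$ are within $\eta$ of each other. If $w_x=w_y$ then $g_{x,n}$ and $g_{y,n}$ agree at a point. Thus $y=g_{x,n}(f^ny)$, and separation gives $x=y$. For small $\theta$ the lemma now follows from \eqref{shadow}.
\end{proof}

\begin{lemma}\label{models}
Every invariant measure has $\eps$-models on every disc, for every $\eps>0$.
\end{lemma}
\begin{proof}
For ergodic measures use Lemma \ref{closing} with connectors. By the ergodic decomposition, any invariant measure can be approximated simultaneously in norm, in entropy and in $\lambda_2$ by rational convex combinations $\sum t_i\mu_i$ of ergodic measures. If $\W_i$ is an $\eps$-model for $\mu_i$ of length $n_i$, and $j_in_i$ is proportional to $t_i$, then $\W_1^{j_1}\cdots\W_r^{j_r}$ is an $\eps$-model for $\sum t_i\mu_i$.
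\end{proof}

Define the compact sets
\[
Y(\eps,N):=\{x\in\Lambda:|S_n\varphi(x)|\le\eps n\text{ for all }n\ge N\}.
\]
Sections 3 to 5 are devoted to the following statement.

\begin{theorem}\label{boxest}
In cases (i), (ii) and (iii) of Theorem \ref{main}, let $s$ be the right hand side of the formula.
\begin{enumerate}
\item[(a)] For each $\eps>0$ there is $N$ with $\lB Y(\eps,N)\ge s-\eps$.
\item[(b)] For each $\theta>0$ there is $\eps>0$ with $\uB Y(\eps,N)\le s+\theta$ for all $N$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{box} and \ref{main}, assuming Theorem \ref{boxest}]
We begin with cases (i) to (iii). If $\varphi=0$ then $Y(\eps,N)=\Lambda$, so the box dimension of $\Lambda$ exists and equals $s$. Recall that $\dP E$ is the infimum of $\sup_j\uB E_j$ over countable closed covers of $E$ (see \cite[Chapter 3]{Fa2}). For general $\varphi$, part (b) therefore gives $\dP E_\varphi(0)\le s$.

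Conversely, let $E_1,E_2,\dots$ be closed sets with $\uB E_j\le t<s$. We shall find a point of $E_\varphi(0)$ outside all of them. Fix a disc $B$. Using (a) and connectors, choose $N_j$ and $Z_j\subset Y(1/j,N_j)\cap\operatorname{int}B$ with $\uB Z_j>t$. Suppose that words $w_1,\dots,w_{j-1}$ have been chosen. Their composition is bi-Lipschitz, so it sends some $y_j\in Z_j$ outside $E_j$. Put $w_j=g_{y_j,n_j}c_j$, where the connector $c_j$ maps $B$ into $B(f^{n_j}y_j,\rho)$. Take $n_j\ge j(N_j+N_{j+1})$ so large that $w_j$ is a word and $w_1\cdots w_j(B)$ misses $E_j$.

These nested sets meet in a point $x\in\Lambda$ which lies in no $E_j$. By \eqref{shadow}, the sum of $\varphi$ over the $j$th block of its orbit is $o(n_j)$. The sum over the first $k$ steps of that block has norm at most $k/j+o(k)+CN_j$. Since $N_j=o(n_{j-1})$, we have $x\in E_\varphi(0)$. Thus $\dP E_\varphi(0)=s$.

In case (iv), extend $W$ to a $C^\infty$ web near $\Lambda$, using a partition of unity and a tubular retraction. Its graph in the projective bundle $\mathbb PTM$ is a surface which covers a neighbourhood of $\Lambda$ twice. Near $\tilde\Lambda$ put $\tilde f(x,\ell)=(fx,\ell')$, where $\ell'$ is the line of the web nearest to $D_xf(\ell)$. This map is smooth, and $\tilde\Lambda$ is an isolated expanding set with dense periodic points. By the spectral decomposition, $\tilde\Lambda$ is a disjoint union of closed transitive pieces, each covering $\Lambda$. Two pieces would be invariant line fields on $\Lambda$, so there is only one. At $(x,\ell)$, the lifts of $\ell$ and of the other line of $W_x$ define two invariant line fields. Finally, the covering is a local isometry for the lifted metric, so it preserves the dimensions in question.
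\end{proof}

\section{Invariant Line Fields}

Two invariant line fields which agree at a point agree at all its preimages, and hence everywhere. For the next three lemmas fix an invariant line field $F$, and write $a=a_F$, $b=b_F$ and $\tau=\tau_F(0)$. The functions $a$ and $b$ are positive and Lipschitz on $\Lambda$.

\begin{lemma}\label{flat}
Let $u$ and $v$ be transverse coordinates near a point of $\Lambda$, and write $d_yv=\beta(y)d_yu$ for $y\in\Lambda$. For $y,z\in\Lambda$ near that point and every $R\ge1$,
\[
|v(z)-v(y)-\beta(y)(u(z)-u(y))|\le Cd(y,z)|u(z)-u(y)|+C_Rd(y,z)^R.
\]
\end{lemma}
\begin{proof}
Suppose first that no non-empty open subset of $\Lambda$ lies in a $C^\infty$ curve. If a smooth function vanishes on an open subset of $\Lambda$, then so does its gradient, by the implicit function theorem. By induction all its derivatives vanish there. In a chart $(u,t)$ this applies to $\partial v/\partial t$, which is therefore $O(r^R)$ within distance $r$ of $y$. The estimate follows on moving from $y$ to $z$ first in the $t$ direction and then in the $u$ direction.

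Otherwise, by the density of preimages, $\Lambda$ lies in a smooth curve near each of its points. As $\Lambda$ is perfect, the tangents to these curves form an invariant line field. It is either nowhere or everywhere equal to $F$. In the first case $|u(z)-u(y)|\asymp d(y,z)$, and Taylor's theorem suffices. In the second case the derivatives of $u$ and $v$ along the curve vanish on a perfect set, and so vanish there to infinite order. Both differences are then $O(d(y,z)^R)$.
\end{proof}

In particular, a subset of $\Lambda$ whose $u$-image has diameter $r$ splits into $O(r^{-2/R})$ sets whose $v$-images have diameter $O(r)$. So $\dH u(E)=\dH v(E)$ for $E\subset\Lambda$ in the common domain, and $\dim_F\nu$ can be computed in any transverse coordinates which cover $\Lambda$.

An \emph{atlas} is a finite family of discs whose interiors cover $\Lambda$, each with a transverse coordinate defined near it. We fix one.

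\begin{lemma}\label{distortion}
There is $\eta_0>0$ with the following property. Let $y,z\in\Lambda$ with $r:=d(y,z)\le\eta_0$. Let $g$ be a branch of length $n$ defined at both points, and put $x=gy$. Let $v$ and $u$ be coordinates of the atlas whose discs contain $\{y,z\}$ and $\{gy,gz\}$ respectively, and put $\delta=|v(y)-v(z)|$. Then, for every $R$,
\begin{gather}
C^{-1}\delta-C_Rr^R\le e^{S_nb(x)}|u(gy)-u(gz)|\le C\delta+C_Rr^R,\label{across}\\
d(gy,gz)\le Ce^{-S_na(x)}r+C_R(\delta+r^R)e^{-S_nb(x)}\sum_{k=0}^ne^{S_k(b-a)(x)}.\label{along}
\end{gather}
\end{lemma}
\begin{proof}
Put $y_k=f^kgy$, $z_k=f^kgz$ and $r_k=d(y_k,z_k)\le e^{-\kappa(n-k)}r$. Choose coordinates $u_k$ of the atlas around $\{y_k,z_k\}$, with $u_0=u$ and $u_n=v$, and set $\delta_k=|u_k(y_k)-u_k(z_k)|/\|d_{y_k}u_k\|$. By invariance $u_k\circ g_{y_k,1}$ is a transverse coordinate, and its differential at $y_{k+1}$ has norm $e^{-b(y_k)}\|d_{y_k}u_k\|$. Lemma \ref{flat} and compactness give
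\[
|\delta_k-e^{-b(y_k)}\delta_{k+1}|\le Cr_{k+1}\delta_{k+1}+C_Rr_{k+1}^R.
\]
For small $\eta_0$ the products $\prod(1\pm Cr_k)$ lie between $1/2$ and $2$. We may assume that $R\kappa>\max b$, so that $\sum_ke^{(n-k)\max b}r_k^R\le C_Rr^R$. Iterating proves \eqref{across}.

Next split the vector from $y_{k+1}$ to $z_{k+1}$ into its components along and orthogonal to $F$. The latter has length at most $\delta_{k+1}+Cr_{k+1}^2$, so
\[
r_k\le e^{-a(y_k)}(1+Cr_{k+1})r_{k+1}+C\delta_{k+1}.
\]
Hence $r_0\le Ce^{-S_na(x)}r+C\sum_ke^{-S_ka(x)}\delta_k$. Bounding $\delta_k$ by \eqref{across} gives \eqref{along}.
\end{proof}

We now show that $\tau$ controls transverse covering numbers, whatever overlaps occur in the projection. The argument adapts Falconer's proof that the box and Hausdorff dimensions of a self-similar set agree \cite{Fa1}. Let $n_t(x)$ be the least $n$ with $S_nb(x)\ge t$, and put
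\[
Z(\eps,t):=\{x\in\Lambda:|S_{n_t(x)}\varphi(x)|\le\eps n_t(x)\}.
\]

\begin{lemma}\label{projection}
For each $\theta\in(0,1)$ there is $\eps>0$ such that, for all large $t$ and each member $(V,u)$ of the atlas, $u(Z(\eps,t)\cap V)$ is covered by $e^{t(\tau+5\theta)}$ intervals of length $e^{-t}$.
\end{lemma}
\begin{proof}
Choose $\eps$ so that $\dim_F\nu\le\tau+\theta$ for all ergodic $\nu$ with $|\varphi(\nu)|\le2\eps$. Fix a disc $B$ of diameter at most $\eta_0$ inside a disc of the atlas, with coordinate $v$. Let $Q\subset Z(\eps,t)\cap V$ have $e^{-t}$-separated $u$-values. By pigeonholing, there is $Q'\subset Q$ with $\#Q'\ge ct^{-1}e^{-3\theta t}\#Q$ such that:
\begin{itemize}
\item $Q'$ has diameter at most $e^{-\theta t}$ and its $u$-values are $e^{-(1-\theta)t}$-separated;
\item $n_t$ takes a constant value $n\asymp t$ on $Q'$;
\item a single connector $c'$ maps $B$ into $B(f^nx,\eta_0)$ for all $x\in Q'$.
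\end{itemize}
Choose a connector $c_0$ such that $w_x=c_0g_{x,n}c'$ is a word on $B$ for each $x\in Q'$, and let $n'$ be their length.

By \eqref{across}, the set $v(w_x(\Lambda\cap B))$ lies within $Ce^{-t}$ of $v(c_0x)$. By \eqref{across} with $R\theta>1$, the numbers $v(c_0x)$ are $ce^{-(1-\theta)t}$-separated. So for large $t$ the sets $w_x(\Lambda\cap B)$ have $v$-images at least $e^{-t}$ apart. Their union has diameter at most $e^{-\theta't}$, where $\theta'>0$ is independent of $t$. The sum of $b$ along each word is at most $t+C$. Apply \eqref{across} once more, with $R\theta'>1$, to the longest common prefix of two distinct compositions of $j$ words. We find that the $v$-images of the corresponding copies of $\Lambda\cap B$ are at least $ce^{-j(t+C)}$ apart.

Let $\nu_0$ be the Bernoulli measure with equal weights on the attractor of the $w_x$. The mass distribution principle gives $\dH v_*\nu_0\ge\log\#Q'/(t+C)$. The measure $\nu=\frac1{n'}\sum_{i<n'}f^i_*\nu_0$ is ergodic and $\nu_0\ll\nu$. By \eqref{shadow}, $|\varphi(\nu)|\le2\eps$ for large $t$. Hence $\log\#Q'\le(t+C)(\tau+\theta)$, which proves the lemma.
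\end{proof}

The last lemma of this section produces invariant line fields from periodic points. Let $\hat\Lambda$ be the part of $\mathbb PTM$ over $\Lambda$, and let $\hat g$ denote the action of a local diffeomorphism $g$ on $\mathbb PTM$.

Let $z$ be periodic and let $p$ be the shortest non-trivial branch fixing $z$. Call $z$ \emph{proximal} if the eigenvalues of $D_zp$ satisfy $|\beta_1|>|\beta_2|$, and let $e_z$ be the eigenline of $\beta_1$. By Sternberg's normal form for contractions \cite{St}, there are $C^\infty$ coordinates on a small open ball $O$ about $z$ in which
\[
p(x_1,x_2)=(\beta_1x_1,\ \beta_2x_2+\gamma x_1^k),\qquad \gamma\in\R,\quad k\ge2.
\]
The vertical line field $V$ on $O$ is preserved by $p$. Every other line converges to $(z,e_z)$ under iteration of $\hat p$, exponentially and locally uniformly. For $x\in\Lambda$ define
\[
\V_x:=\{D_yf^n(V_y):n\ge0,\ y\in O\cap\Lambda,\ f^ny=x\}.
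\]
We call $z$ \emph{twisted} if $\V_z$ contains a line other than the eigenlines $e_z$ and $V_z$.

\begin{lemma}\label{twisted}
Let $z$ be proximal.
\begin{enumerate}
\item[(a)] In case (i), $z$ is twisted, and every $\xi\in\hat\Lambda$ can be mapped arbitrarily close to $(z,e_z)$ by a branch.
\item[(b)] In case (ii), $z$ is twisted provided that $e_z=F_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each line of $\V_x$ extends, by means of its branch, to a smooth line field near $x$ which belongs to $\V$ at the points of $\Lambda$. So $\{x:\#\V_x\ge k\}$ is open. It is also forward invariant, because $D_xf(\V_x)\subset\V_{fx}$. By the density of preimages it is empty or all of $\Lambda$. Thus $\#\V_x$ is constant, and if the constant is $1$ or $2$ then $\V$ is an invariant line field or web.

In case (i) it follows that $\#\V_x\ge3$ for all $x$, so $z$ is twisted. Given $\xi=(x,\ell)$, some line of $\V_x$ differs from $\ell$. Its branch takes $\xi$ to a non-vertical line over $O$, and we then iterate $p$.

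In case (ii), $V$ and $F$ differ throughout $O\cap\Lambda$, since both are preserved by $p$ and they differ at $z$. So $F_x\notin\V_x$ for all $x$. As $F$ is the only invariant line field, $\#\V_z\ge2$, and $z$ is twisted.
\end{proof}

\section{Proof of the Lower Bound}

We shall use the following observation without comment. Suppose that the average of $\varphi$ along each word of a finite family has norm at most $\eps$. Then there is $N$ such that $Y(2\eps,N)$ contains the attractor of the family. Given $N_0$, we may also arrange that it contains the images of $Y(\eps,N_0)\cap B$ under all compositions of the words.

\begin{lemma}\label{separation}
Let $\W$ be a set of words of a common length, with $2\|(D_yw)^{-1}\|\le K$ for $w\in\W$ and $y\in\Lambda\cap B$. Then the sets $w(\Lambda\cap B)$, $w\in\W^j$, are at least $cK^{-j}$ apart.
\end{lemma}
\begin{proof}
For some $\eta>0$, each word of $\W$ shrinks the distance between $\eta$-close points of $\Lambda\cap B$ by a factor of at most $K$. Any two points become $\eta$-close after boundedly many words. So a member of $\W^i$ shrinks distances in $\Lambda\cap B$ by at most $CK^i$. Apply this to the longest common prefix, recalling that the words of $\W$ have disjoint images.
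\end{proof}

\begin{lemma}\label{trivial}
For $\mu\in\M_0$ and $\eps>0$ there is $N$ with $\dH Y(\eps,N)\ge h(\mu)/\lambda_1(\mu)-\eps$.
\end{lemma}
\begin{proof}
Let $\theta>0$. By \eqref{subadd}, a sufficiently accurate model of large length $n$ satisfies Lemma \ref{separation} with $K=e^{n(\lambda_1(\mu)+\theta)}$. Apply the mass distribution principle to its attractor.
\end{proof}

The next lemma is the nonlinear form of Reeve's use of two time scales.

\begin{lemma}\label{twoscales}
If $F$ is an invariant line field and $\eps>0$, there is $N$ with $\lB Y(\eps,N)\ge s_F(0)-\eps$.
\end{lemma}
\begin{proof}
Take $\mu\in\M_0$ with $a(\mu)\ge b(\mu)$, and let $\theta>0$ be small. Use the definition of $\tau$, the ergodic theorem and the countable stability of $\dH$. We obtain $N_0$, a disc $B$ and a transverse coordinate $v$ near $B$ such that $E=Y(2\theta,N_0)\cap B$ is non-empty and $\dH v(E)>\tau-\theta$. Add $(B,v)$ to the atlas.

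Let $\W$ be a $\theta$-model for $\mu$ on $B$, of length $n$. The averages of $a$ and $b$ along its words are within $C_0\theta$ of $a(\mu)$ and $b(\mu)$. Put $\bar a=a(\mu)+2C_0\theta$ and $\bar b=b(\mu)+C_0\theta<\bar a$. In orthonormal frames adapted to $F$, the matrix of $Df$ is triangular with diagonal entries $\pm e^a$ and $\pm e^b$. After replacing $\W$ by a power, Lemma \ref{separation} therefore applies with $K=e^{n\bar a}$.

Given a large $T$, put $j=\lfloor T/(n\bar a)\rfloor$ and $t=(1-\bar b/\bar a)T$. Since $\lB v(E)>\tau-\theta$, there is a set $Q\subset E$ of at least $ce^{t(\tau-3\theta)}$ points, of diameter at most $e^{-\theta t}$, whose $v$-values are $e^{-t}$-separated. Consider the points $wy$ with $w\in\W^j$ and $y\in Q$. Those with different $w$ are $ce^{-T}$ apart by Lemma \ref{separation}. Those with the same $w$ are $ce^{-jn\bar b-t}\ge ce^{-T}$ apart, by \eqref{across} with $R\theta>1$. All of them lie in $Y(4\theta,N)$, with $N$ independent of $T$. Hence
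\[
\lB Y(4\theta,N)\ge\frac{h(\mu)-\theta}{\bar a}+\Big(1-\frac{\bar b}{\bar a}\Big)(\tau-3\theta).\qedhere
\]
\end{proof}

We turn to $s_0$ and $s^*_F$. A \emph{cone field} $\cone$ over $B$ consists of the pairs $(y,\ell)$, $y\in\Lambda\cap B$, such that $\ell$ makes an angle of at most $\omega$ with a given continuous field of lines, where $0<\omega<\pi/2$. A word $w$ \emph{preserves} $\cone$ if $\hat w$ maps $\cone$ to pairs for which this angle is less than $\omega$. The fixed point $z$ of $w$ is then proximal, and $\hat w^m(\cone)$ shrinks to $(z,e_z)$.

\begin{lemma}\label{insertion}
Let $\W$ be a set of sufficiently long words of a common length which preserve $\cone$, and suppose that the fixed point $z$ of $p\in\W$ is twisted. Then there is a branch $c_0$ such that, for large $m$ and then large $m'$, the family
\[
\W':=(\W\setminus\{p\})\cup\{p^{m'},\ p^mc_0p^m\}
\]
preserves $\cone$ and satisfies the hypotheses of Theorem \ref{lptx} in a chart.
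\end{lemma}
\begin{proof}
Choose $c_0$ with $c_0z\in O$ such that $\ell=(D_zc_0)^{-1}V_{c_0z}$ is not an eigenline at $z$. Then $\hat c_0(z,e_z)$ is not vertical. Since $\hat p^m(\cone)$ shrinks to $(z,e_z)$, the branch $w=p^mc_0p^m$ is a word preserving $\cone$ for large $m$, and $w(B)\subset p(B)$.

A branch fixing $z$ preserves both eigenlines, so $c_0z\neq z$. Hence $z\notin w(B)$ for large $m$, and $p^{m'}(B)$ misses $w(B)$ for large $m'$. Thus the words of $\W'$ have disjoint images. The cone field gives a dominated splitting.

The strong direction at $z$ for a given past is the limit of the directions most contracted by the branches along that past. For the past which uses only $p^{m'}$ it is $V_z$. For the past which uses $w$ once and then $p^{m'}$ for ever, it is $(D_zw)^{-1}V_{wz}=(D_zp^m)^{-1}\ell\ne V_z$.
\end{proof}

We say that a $\theta$-model of length $n$ is \emph{twisted with exponent $\lambda$} if it preserves a cone field $\cone$, contains a word whose fixed point is twisted, and satisfies
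\begin{equation}\label{weak}
\|D_yw|_\ell\|\ge e^{-n(\lambda+\theta)}\qquad(w\in\W,\ (y,\ell)\in\cone).
\end{equation}
These properties pass to powers.

\begin{lemma}\label{lyapunov}
Suppose that $\mu\in\M_0$ has twisted $\theta$-models with exponent $\lambda\in(0,J(\mu)/2]$ for every $\theta>0$. Then for each $\eps>0$ there is $N$ with
\[
\dH Y(\eps,N)\ge L(h(\mu),J(\mu)-\lambda,\lambda)-\eps.
\]
\end{lemma}
\begin{proof}
We may assume that $h(\mu)>0$. Take such a model $\W$, of large length $n$, and form $\W'$. For large $m$ its attractor lies in some $Y(4\theta,N)$. Give equal weights to the words of $\W\setminus\{p\}$, and very small positive weights to the two new words. By \eqref{weak}, the entropy and exponents of this Bernoulli measure satisfy
\[
H\ge n(h(\mu)-O(\theta)),\quad\chi_2\le n(\lambda+O(\theta)),\quad\chi_1+\chi_2\le n(J(\mu)+O(\theta)).
\]
Put $t=L(h(\mu),J(\mu)-\lambda,\lambda)$, which is at most $2$ by Ruelle's inequality. If $t\le1$ then $h(\mu)=t\lambda$, so $H\ge t\chi_2-O(\theta n)$. If $t>1$ then $h(\mu)=(2-t)\lambda+(t-1)J(\mu)$, so $H\ge\chi_2+(t-1)\chi_1-O(\theta n)$. Since $\chi_2\ge\kappa n$, in both cases $L(H,\chi_1,\chi_2)\ge t-O(\theta)$. Now apply Theorem \ref{lptx}.
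\end{proof}

\begin{lemma}\label{modelsii}
In case (ii), each invariant $\mu$ with $a(\mu)<b(\mu)$ has twisted $\theta$-models with exponent $a(\mu)$ for every $\theta>0$.
\end{lemma}
\begin{proof}
Take a sufficiently accurate model. Each $\hat w$ preserves $F$, and its derivative along the fibres at $F$ has modulus $e^{S_n(a-b)}<1$. So the model preserves a thin cone field about $F$, on which \eqref{weak} holds. The fixed point $z$ of any of its words has $e_z=F_z$, and is twisted by Lemma \ref{twisted}.
\end{proof}

\begin{lemma}\label{modelsi}
In case (i), suppose that some invariant measure has distinct exponents. Then there is a cone field with respect to which every invariant $\mu$ has twisted $\theta$-models with exponent $\lambda_2(\mu)$, for every $\theta>0$.
\end{lemma}
\begin{proof}
\emph{Step 1: contraction in the projective bundle.} Let $\mu$ be ergodic with $\lambda_1>\lambda_2$. Let $E(x)$ be the Oseledets line with growth rate $\lambda_2$, and let $\hat\mu$ be the lift of $\mu$ to the graph of $E$. The derivative of $\hat f$ along the fibre at $(x,\ell)$ has modulus $e^{J(x)}\|D_xf|_\ell\|^{-2}$. So the exponents of $\hat\mu$ are $\lambda_1$, $\lambda_2$ and $\lambda_1-\lambda_2$, all of them positive. Hence, for some $q$, the function $\Psi=q^{-1}\log\|(D\hat f^q)^{-1}\|$ has integral $-3\kappa'<0$.

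Almost every backward orbit $(\xi_{-n})$ in the natural extension satisfies $\sum_{i=1}^n\Psi(\xi_{-i})\le C-2\kappa'n$ for all $n$, with $C$ depending on the orbit. Use \eqref{subadd}, the uniform continuity of $\Psi$ and induction on $n$. They show that the inverse branches of $\hat f^n$ along the orbit are $C'e^{-\kappa'n}$-Lipschitz on a ball about $\xi_0$ whose radius is independent of $n$. Thus there are a compact set $P$ of backward orbits, of positive measure, and a small ball $\mathcal U$ containing all their $\xi_0$, such that this bound holds on the doubled ball $2\mathcal U$ with a uniform constant.

By Poincar\'e recurrence, one of these branches maps $2\mathcal U$ into its interior as a contraction. Its fixed point has the form $(z',e_{z'})$ with $z'\in\Lambda$ proximal.

\emph{Step 2: the cone field.} By Step 1 there is a proximal point. Fix one, $z$, with branch $p$. Let $\cone$ be a cone field about $e_z$ over a disc $B$ centred at $z$, so small that $\hat p^m(\cone)$ shrinks exponentially to $(z,e_z)$. Lemma \ref{twisted}(a) and compactness give a finite set of branches such that any sufficiently small subset of $\hat\Lambda$ is mapped by one of them into a prescribed neighbourhood of $(z,e_z)$. Consequently, if $n$ is large and $\hat g_{x,n}\hat c'(\cone)$ has small diameter, then $w_x=c_xg_{x,n}c'$ is a word preserving $\cone$ for some $c_x$ in that finite set. The fixed point of any word preserving $\cone$ is twisted, again by Lemma \ref{twisted}(a).

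\emph{Step 3: ergodic $\mu$ with $\lambda_1>\lambda_2$.} Apply Lemma \ref{twisted}(a) to the point $z'$ of Step 1 and to $\xi=(z,e_z)$, and precompose with a power of $p$. This gives a branch $c'$ with $\hat c'(\cone)\subset2\mathcal U$. Let $P_n$ be the set of base points of $\xi_{-n}$ for orbits in $P$. Then $\mu(P_n)$ is bounded below, and for $x\in P_n$ Step 2 provides a word $w_x$. The contraction on $2\mathcal U$ is exponential, so $\|D_yw_x|_\ell\|\asymp\|D_xf^n|_{E(x)}\|^{-1}$ on $\cone$. Thus \eqref{weak} holds with $\lambda=\lambda_2$, except for a set of $x$ whose measure tends to zero. Lemma \ref{closing} now gives the model.

\emph{Step 4: ergodic $\mu$ with $\lambda_1=\lambda_2$.} Put $K_n=\log(\|Df^n\|\,\|(Df^n)^{-1}\|)\ge0$. Given a small $\theta_1>0$, choose $q$ with $K_q(\mu)<\theta_1q$. Let $P_n$ be the set where $m_n(x)$ is close to $\mu$, and let $x\in P_n$ with $n$ large. By \eqref{subadd}, $K_k\le2\theta_1n$ throughout the image of $g_{x,n}$, for all $k\le n$.

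The derivative of $\hat g_{x,n}$ is block triangular. Its diagonal blocks have norms at most $1$ and $e^{K_n}$, and by the chain rule its remaining block has norm at most $C\sum_{k\le n}e^{K_k}$. So $\hat g_{x,n}$ is $e^{3\theta_1n}$-Lipschitz. Take $c'=c_0p^m$, where $c_0$ is a connector from $B$ to $B(f^nx,\rho)$. For a suitable $m=O(\theta_1n)$ the diameter of $\hat g_{x,n}\hat c'(\cone)$ tends to zero, and Step 2 provides $w_x$. Along these orbits,
\[
\log\|Df^n\|=\tfrac12(S_nJ+K_n)\le n(\lambda_2+O(\theta_1)).
\]
So \eqref{weak} holds for small $\theta_1$, and Lemma \ref{closing} gives the model.

\emph{Step 5: general $\mu$.} Concatenate the models of ergodic measures as in Lemma \ref{models}. They all preserve $\cone$, so the bounds \eqref{weak} multiply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boxest}(a)]
In case (i) use Lemmas \ref{lyapunov} and \ref{modelsi}, noting that $J(\mu)=\lambda_1(\mu)+\lambda_2(\mu)$. If no measure has distinct exponents, use Lemma \ref{trivial} instead. Lemma \ref{twoscales} gives the bounds $s_F$ and $s_G$ in cases (ii) and (iii). Lemmas \ref{lyapunov} and \ref{modelsii} give the bound $s_F^*$ in case (ii), since a measure with $a(\mu)=b(\mu)$ contributes equally to $s_F$ and $s_F^*$.
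\end{proof}

\section{Proof of the Upper Bound}

\begin{lemma}\label{counting}
Let $\psi$ and $\gamma$ be continuous, and suppose that $h(\mu)\le\psi(\mu)$ for all $\mu\in\M_0$ with $\gamma(\mu)\ge0$. Given $\theta,\eta>0$, there are $\eps',C>0$ such that
\[
\sum_{x\in S}e^{-S_n\psi(x)}\le Ce^{\theta n}
\]
for every $(n,\eta)$-separated set $S$ on which $|S_n\varphi|\le\eps'n$ and $S_n\gamma\ge0$.
\end{lemma}
\begin{proof}
Otherwise the bound fails with $\eps'=1/j$ and $C=j$, for sets $S^{(j)}$ and times $n_j\to\infty$. Average the measures $m_{n_j}(x)$ over $S^{(j)}$ with weights proportional to $e^{-S_{n_j}\psi(x)}$. A limit $\mu$ of these averages lies in $\M_0$ and has $\gamma(\mu)\ge0$. Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{Wa} shows that $h(\mu)-\psi(\mu)\ge\theta$, a contradiction.
\end{proof}

Fix a small $\theta>0$. In each case we shall cover $Y=Y(\eps,N)$ by $e^{(s+O(\theta))T}$ balls of radius $e^{-T}$, for small $\eps$ and all large $T$. On $Y$ we have $|S_n\varphi|\le\eps n+N\|\varphi\|_\infty$ for all $n$. So, given $\eps'$ and $C$, we can choose $\eps$ such that for every $N$ and all large $T$,
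\begin{equation}\label{window}
|S_l\varphi(f^kx)|\le\eps'l\qquad(x\in Y,\ k\le CT,\ l\ge\theta T/C).
\end{equation}
Write $B_n(x):=g_{x,n}(\bar B(f^nx,\eta))$. As $x$ runs through a maximal $(n,\eta)$-separated subset of a given subset of $\Lambda$, the sets $B_n(x)$ cover that subset.

\begin{proof}[Proof of Theorem \ref{boxest}(b) in case (i)]
We follow the covering argument of Feng and Simon \cite{FS}. We may assume that $t:=s+\theta\le2$. Let $l_{1,q}\ge l_{2,q}$ be the logarithms of the singular values of $Df^q$. Put
\[
(\psi_q,l_q):=\begin{cases}(t\,l_{2,q},\ l_{2,q})&\text{if }t\le1,\\ (l_{2,q}+(t-1)l_{1,q},\ l_{1,q})&\text{if }t>1.\end{cases}
\]
The sequence $\psi_q$ is superadditive, and $h(\mu)<\lim_q\psi_q(\mu)/q$ on $\M_0$. Entropy is upper semicontinuous, so the sets $\{\mu\in\M_0:h(\mu)<\psi_q(\mu)/q\}$, $q=2^j$, form an increasing open cover of $\M_0$. By compactness one function $\psi=\psi_{q_0}/q_0$ satisfies $h(\mu)\le\psi(\mu)$ on $\M_0$. By \eqref{subadd}, $\psi_q\ge S_q\psi-C_0$ for all $q$.

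Once $q$ is fixed and $\eta$ is small, $g_{x,q}$ is nearly linear on $B(f^qx,3\eta)$. It maps a ball of radius $r$ inside this set into the union of at most $C_1e^{tl_q(x)-\psi_q(x)}$ balls of radius $re^{-l_q(x)}$, where $C_1$ is absolute. Choose $q$ with $C_0+\log C_1\le\theta q$.

Let $n(x)=jq$, where $j$ is least such that $\sum_{i<j}l_q(f^{iq}x)\ge T$. Then $n=n(x)\asymp T$. Pull back $q$ steps at a time, discarding balls which miss the set being covered. This covers $B_n(x)$ by $Ce^{tT+\theta n-S_n\psi(x)}$ balls of radius $e^{-T}$. Sum over a maximal separated subset of $\{x\in Y:n(x)=n\}$, using Lemma \ref{counting} with $\gamma=0$, and then over the $O(T)$ values of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boxest}(b) in case (ii)]
Let $\sigma=0$ if $s\le1$ and $\sigma=1$ otherwise. Put
\[
\psi_1:=sa+\sigma(s-1)(b-a),\qquad\psi_2:=sa-\tau(a-b).
\]
Let $\mu\in\M_0$. Since $s\ge s_F^*(0)$, we have $h(\mu)\le\psi_1(\mu)$ when $b(\mu)\ge a(\mu)$. Since $s\ge s_F(0)$, we have $h(\mu)\le\psi_2(\mu)$ when $a(\mu)\ge b(\mu)$.

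For $x\in Y$ write $\Delta_j=S_j(b-a)(x)$. Let $n$ be least such that
\[
S_na(x)+\sigma\max_{0\le j\le n}\Delta_j\ge T.
\]
Let $k$ attain this maximum, and put $t=\Delta_k-\Delta_n$. Then $\Delta_k\ge0$, $t\ge0$, and both $n$ and $t$ are $O(T)$. Divide $Y$ into $O(T^3)$ classes according to $(n,k,\lceil t\rceil)$. Fix a class and a maximal $(n,\eta)$-separated subset $S$ of it, where $\eta$ is small in terms of the atlas.

Let $x\in S$, and consider the image under $f^n$ of the part of the class in $B_n(x)$. If $t\ge\theta T$, this image lies in $Z(\eps',\lceil t\rceil)$ by \eqref{window}. By Lemma \ref{projection}, or trivially if $t<\theta T$, it splits into $e^{\tau t+O(\theta T)}$ pieces of diameter at most $e^{-\theta T}$, on each of which a transverse coordinate varies by at most $e^{-t}$.

Pull a piece back by $g_{x,n}$ and apply Lemma \ref{distortion}, with $R$ fixed so that $R\theta T\ge t$. Note that $S_nb+t=S_na+\Delta_k$ and that $\Delta_j\le\Delta_k$ for $j\le n$. So the resulting set has diameter at most $CTe^{-S_na(x)}$, and a transverse coordinate varies on it by at most $Ce^{-S_na(x)-\Delta_k}$. It is therefore covered by $CT^2e^{\sigma\Delta_k}$ balls of radius $e^{-S_na(x)-\sigma\Delta_k}\le e^{-T}$. As $S_na(x)+\sigma\Delta_k=T+O(1)$, we have
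\[
\tau t+\sigma\Delta_k=sT-S_k\psi_1(x)-S_{n-k}\psi_2(f^kx)+O(1).
\]
The number of balls needed for the whole class is thus at most
\[
e^{(s+O(\theta))T}\sum_{x\in S}e^{-S_k\psi_1(x)-S_{n-k}\psi_2(f^kx)}.
\]

Take a maximal $(k,\eta/2)$-separated set $S'\subset S$ and a maximal $(n-k,\eta/2)$-separated set $S''\subset f^kS$. Assigning to $x\in S$ a pair which shadows $x$ and $f^kx$ gives an injection into $S'\times S''$. Hence the last sum is at most
\[
C\sum_{y\in S'}e^{-S_k\psi_1(y)}\sum_{y\in S''}e^{-S_{n-k}\psi_2(y)}.
\]
On $S'$ we have $S_k(b-a)\ge0$, and on $S''$ we have $S_{n-k}(a-b)\ge0$. So each of these two sums is $e^{O(\theta T)}$. This is trivial if its time is less than $\theta T$, and otherwise it follows from \eqref{window} and Lemma \ref{counting}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boxest}(b) in case (iii)]
The angle between $F$ and $G$ is bounded below. Hence $S_nb_F=S_na_G+O(1)$ and $S_nb_G=S_na_F+O(1)$, and transverse coordinates for $F$ and $G$ together form a chart.

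Let $n$ be least such that $\max\{S_na_F(x),S_na_G(x)\}\ge T$. By symmetry it suffices to cover the points of $Y$ with $t:=S_n(a_F-a_G)(x)\ge0$. Divide them into classes according to $(n,\lceil t\rceil)$. As in case (ii), use $F$ to cut the image under $f^n$ of the part of a class in $B_n(x)$ into $e^{\tau t+O(\theta T)}$ pieces, where $\tau=\tau_F(0)$.

Apply \eqref{across} to both line fields. On the preimage of a piece, the coordinate for $F$ varies by at most $Ce^{-S_na_G(x)-t}\le Ce^{-T}$, and the coordinate for $G$ by at most $Ce^{-S_na_F(x)}\le Ce^{-T}$. So boundedly many balls cover it. With $\psi=sa_F-\tau(a_F-a_G)$ we have $\tau t=sT-S_n\psi(x)+O(1)$. Since $s\ge s_F(0)$, Lemma \ref{counting} applies with $\gamma=a_F-a_G$ and gives the required bound.
\end{proof}

Theorem \ref{boxest} is proved, and with it Theorems \ref{box} and \ref{main}.

\section{The Shape of the Spectrum}

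\begin{corollary}
On every smooth surface repeller the packing spectrum is upper semicontinuous on $A(\varphi)$.
\end{corollary}
\begin{proof}
It suffices to consider the point $0$. If $|\alpha|<\eps$ then $E_\varphi(\alpha)\subset\bigcup_NY(\eps,N)$. Apply Theorem \ref{boxest}(b), on $\tilde\Lambda$ if necessary.
\end{proof}

\begin{corollary}
Suppose that there is no invariant line field and no invariant web. Then the packing spectrum has convex superlevel sets and attains the value $\dP\Lambda$. Moreover $\dH E_\varphi(\alpha)=\dP E_\varphi(\alpha)$ on the relative interior of $A(\varphi)$. In particular $\dH\Lambda=\dP\Lambda$.
\end{corollary}
\begin{proof}
For $t\le1$ the condition $L(h,\lambda_1,\lambda_2)\ge t$ reads $h\ge t\lambda_2$, and for $1\le t\le2$ it reads $h\ge(2-t)\lambda_2+(t-1)J$. Both $h$ and $-\lambda_2$ are affine and upper semicontinuous. So these conditions define compact convex sets of measures, and the first two assertions follow from Theorem \ref{main}(i).

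Now let $\alpha$ be relatively interior, and take $\mu\in\M_\alpha$ with $h(\mu)>0$. Choose invariant measures $\mu_0,\dots,\mu_r$ whose integrals span a simplex which is a relative neighbourhood of $\alpha$ in $A(\varphi)$. Let $\theta\ll\delta\ll1$. Suppose that Lemma \ref{modelsi} applies. Take twisted $\theta$-models $\W_i$ of a common large length for the measures $(1-\delta)\mu+\delta\mu_i$, and form $\W'$ from their union.

For a probability vector $(t_i)$, spread the weight $t_i$ evenly over $\W_i\setminus\{p\}$, and mix in a very small multiple of the uniform weights on $\W'$. The calculation in Lemma \ref{lyapunov} shows that the resulting Bernoulli measure has dimension at least $L(h(\mu),\lambda_1(\mu),\lambda_2(\mu))-O(\delta)$. Its almost sure Birkhoff average lies in $A(\varphi)$, depends continuously on $(t_i)$, and is within $O(\theta)$ of $(1-\delta)\alpha+\delta\sum t_i\varphi(\mu_i)$. By Brouwer's theorem it equals $\alpha$ for some $(t_i)$. Hence $\dH E_\varphi(\alpha)\ge s_0(\alpha)$.

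If no measure has distinct exponents, argue in the same way with ordinary models, using Lemma \ref{separation} in place of Theorem \ref{lptx}.
\end{proof}

\section{Examples}

We first recover the formula from which we started.

\begin{example}
For a Bedford--McMullen carpet whose first level pieces are disjoint, Theorem \ref{main}(iii) reduces to Theorem \ref{reeve}.
\end{example}
\begin{proof}
Let $F$ be horizontal and $G$ vertical. Then $a_F=\log r_1$, $b_F=\log r_2$ and $s_G=0$. The projection $\pi$ is a transverse coordinate for $F$, so $\dim_F\nu=h(\pi_*\nu)/\log r_2$. Upper semicontinuity of entropy and approximation by block Bernoulli measures give $\tau_F(\alpha)=\sup_{\M_\alpha}h(\pi_*\nu)/\log r_2$.
\end{proof}

The second example has no dominated splitting. An arbitrarily small nonlinear term moves it from case (iii) to case (ii), which raises one half of the spectrum and leaves the other half unchanged.

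\begin{example}
For small $\eps$ let $\Lambda_\eps$ be the attractor of
\begin{align*}
g_1(x,y)&=\Big(\frac x4,\frac y{16}\Big),& g_2(x,y)&=\Big(\frac x4,\frac{y+2}{16}\Big),\\
g_3(x,y)&=\Big(\frac{x+8}{16},\frac{y+3}4\Big),& g_4(x,y)&=\Big(\frac{x+15}{16},\frac{y+3}4+\eps x^2\Big).
\end{align*}
Let $f=g_i^{-1}$ near $g_i\Lambda_\eps$, and let $\varphi$ be the indicator function of $g_1\Lambda_\eps\cup g_2\Lambda_\eps$. Put $H=-\alpha\log_2\alpha-(1-\alpha)\log_2(1-\alpha)$. Then
\[
\dP E_\varphi(\alpha)=\begin{cases}
\dfrac{H+1-\alpha}{4-2\alpha}+\dfrac{\alpha}{2+2\alpha}&\text{if }\alpha\ge\frac12,\\[3mm]
\dfrac{H+\alpha}{2+2\alpha}+\dfrac{1-\alpha}{4-2\alpha}&\text{if }\alpha\le\frac12,\ \eps=0,\\[3mm]
\dfrac{H+1}{2+2\alpha}&\text{if }\alpha\le\frac12,\ \eps\ne0.
\end{cases}
\]
\end{example}
\begin{proof}
The vertical line field $F$ is invariant. In units of $\log2$, every $\mu\in\M_\alpha$ has $a_F(\mu)=2+2\alpha$ and $b_F(\mu)=4-2\alpha$, and the largest entropy is $H+1\le2$. The coordinate $x$ maps $\Lambda_\eps$ onto a strongly separated self-similar set and identifies $g_1$ with $g_2$. Hence $\tau_F(\alpha)=(H+1-\alpha)/(4-2\alpha)$. When $\eps=0$ the horizontal field $G$ is invariant too, and likewise $\tau_G(\alpha)=(H+\alpha)/(2+2\alpha)$.

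When $\eps\neq0$, a second invariant line field would have a bounded slope $t$ with $t\circ g_3=4t$ and $t\circ g_4=4t+32\eps x$. The first equation forces $t=0$, which contradicts the second. The formulae now follow from Theorem \ref{main}.
\end{proof}

\section{Generalisations and Open Questions}

Sections 2 to 5 do not use the finite dimension of $\R^d$. So Theorem \ref{main} holds for continuous potentials with values in a Banach space. Take $\varphi=(2^{-j}\varphi_j)_j$, with values in $\ell^2$, where $(\varphi_j)$ is dense in the unit ball of $C(\Lambda)$. This gives the packing dimension of the set of generic points of any invariant measure $\mu$, ergodic or not. In case (i) it is $L(h(\mu),\lambda_1(\mu),\lambda_2(\mu))$.

Theorem \ref{box} fails in dimensions four and higher, by Banaji's example \cite{Ban}. We also make no claim for maps of finite smoothness, since the exponent $R$ in Lemma \ref{flat} has to tend to infinity as our error terms tend to zero.

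Several questions remain. Jurga \cite[Question 5.2]{Ju} also asked about basic sets of diffeomorphisms, and it is natural to ask whether their box dimension exists for $C^\infty$ diffeomorphisms of three-manifolds. Reeve \cite{Re} considered sets on which the averages have a prescribed set of accumulation points, and he raised the problem of the packing spectrum for local dimension. Our method treats neither on a general surface repeller, because \eqref{window} relies on the convergence of a single Birkhoff average. It would be interesting to know whether the four cases of Theorem \ref{main} govern those problems as well.

\end{document}
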